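\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{Sums of a prime and a norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
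A theorem of Linnik, conjectured by Hardy and Littlewood, counts the representations of a large integer $N$ as a prime plus a norm from $\mathbb{Q}(i)$. Here we prove the corresponding asymptotic formula for every number field. In particular, given any number field, every large integer is the sum of a prime and the norm of an algebraic integer of that field. The proof carries the determinant method for shifted primes over from fixed shifts to the shift $N$, and uses the recently established zero-free half-plane for Dirichlet $L$-functions.

As a second application, we obtain an asymptotic formula for $\sum_{p<N}\tau_k(N-p)$ for every $k$.
\end{abstract}

\maketitle

\section{Introduction}
Many binary additive problems ask for the size of
\begin{equation}
\label{eq:basic}
\sum_{p<N} f(N-p),
\end{equation}
where $f$ is a multiplicative function and $N$ is a large integer. The classical approach is to write $f$ as a sum over divisors and then count primes in the resulting arithmetic progressions. This works when the divisors can be kept below about $N^{1/2}$.

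The standard example is the equation $N=p+x^2+y^2$. Hardy and Littlewood~\cite{HL} conjectured an asymptotic formula for its number of solutions. Hooley~\cite{Hooley} proved it under the generalized Riemann hypothesis, and Linnik~\cite{Linnik} proved it unconditionally by his dispersion method, which also handles Titchmarsh's~\cite{Titchmarsh} case $f=\tau$. For other binary quadratic forms see Bredikhin and Linnik~\cite{BL} and A.~I.~Vinogradov~\cite{Vinogradov}, and for sharper error terms see Assing, Blomer and Li~\cite{ABL}.

These results concern norms from quadratic fields. For a field of degree $k\geq 3$, or for $f=\tau_k$, the moduli reach $N^{1-1/k}$, well beyond the known levels of distribution of the primes.

In 2026, OpenAI~\cite{OAIdil, OAIPD} introduced a method for shifted primes which needs no such level of distribution. It has been developed by L\"u, Wang and Wu~\cite{LWW}; see also Walsh~\cite{Walsh} for correlations of divisor functions. Hu, L\"u, Wang and Wu~\cite{HLWW} used it to evaluate $\sum_{p \leq x}\tau_k(p+h)$, and Hughes~\cite{Hughes} treated $\sum_{p \leq x} f(p+h)$ for general divisor-bounded multiplicative $f$. In these theorems the shift $h$ is fixed, so they say nothing about~\eqref{eq:basic}, where the shift is as large as the primes. The aim of this paper is to treat~\eqref{eq:basic} for every large $N$.

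Let $K$ be a number field of degree $k \geq 2$. Write $\kappa_K$ for the residue of its zeta function at $1$, $h_K^+$ for its narrow class number, and $r_K(n)$ for the number of integral ideals of norm $n$. Given a narrow ideal class $\mathcal{C}$, fix an integral ideal $\mathfrak{b}\in\mathcal{C}^{-1}$ and let $\Phi(\alpha)=\Nm(\alpha)/\Nm(\mathfrak{b})$ be the associated norm form on $\mathfrak{b}$. Let $g(d)$ be the proportion of $\alpha\in\mathfrak{b}/d\mathfrak{b}$ with $\Phi(\alpha)\equiv N \pmod d$, and put
\[
\mathfrak{S}_{\mathcal{C}}(N)=\prod_p\frac{1-g(p)}{1-1/p}.
\]

\begin{thm}
\label{th:norm}
There is $c=c(k)>0$ such that, for all large $N$, the number of pairs $(p,\mathfrak{a})$ with $\mathfrak{a}\in\mathcal{C}$ an integral ideal and $p+\Nm(\mathfrak{a})=N$ equals
\[
\frac{\kappa_K}{h_K^+}\,\mathfrak{S}_{\mathcal{C}}(N)\,\frac{N}{\log N}\left(1+O_K\left((\log N)^{-c}\right)\right).
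\]
Moreover $\mathfrak{S}_{\mathcal{C}}(N)\asymp_K\prod_{p\mid N}(1-1/p)^{r_K(p)-1}$. In particular every sufficiently large integer is of the form $p+\Nm(\alpha)$ with $\alpha\in\mathcal{O}_K$ totally positive.
\end{thm}

For $K=\mathbb{Q}(i)$ this is Linnik's theorem. For $K=\mathbb{Q}(\sqrt[3]{2})$ it shows that every large integer is a prime plus a positive value of $x^3+2y^3+4z^3-6xyz$. We know of no earlier result of this kind in degree at least three, even for the existence of a representation. The same proof solves the higher order Titchmarsh problem with shift $N$.

\begin{thm}
\label{th:divisor}
Let $k\geq 2$. There is $c=c(k)>0$ such that, for all large $N$,
\[
\sum_{p<N}\tau_k(N-p)=\mathfrak{S}_k(N)\frac{N(\log N)^{k-2}}{(k-1)!}\left(1+O_k\left((\log N)^{-c}\right)\right),
\]
where
\[
\mathfrak{S}_k(N)=\prod_{p\mid N}\left(1-\frac1p\right)^{k-1}\prod_{p\nmid N}\frac{1-p^{-1}(1-1/p)^{k-1}}{1-1/p}.
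\]
\end{thm}

Both theorems follow from a general comparison, according to which the primes in~\eqref{eq:basic} may be replaced by integers without small prime factors. We postpone its statement until the assumptions are in place (see Theorem~\ref{th:general} below). It is the analogue for~\eqref{eq:basic} of~\cite[Theorem 7]{Hughes}, with a weaker saving.

Our results rely on the theorem of OpenAI~\cite{OAIQRH}, at present a preprint, that Dirichlet $L$-functions have no zeros in $\Re s>7/8$. Any fixed zero-free half-plane $\Re s>\sigma_0$ with $\sigma_0<1$ would suffice. All other results that we quote without proof are in the published literature.

Let us describe the proof and its sources. As in Chen's switching principle~\cite{Chen}, we exchange the roles of the two summands: we look for primes in the sequence $N-n$, keeping $f(n)$ as a weight. Integers $n$ lacking prime factors in certain ranges are removed by an upper bound sieve applied to $N-n$. For the others we extract those prime factors by Ramar\'e's identity. Both steps are as in~\cite{Hughes}.

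What remains is a bilinear problem, for which we follow the determinant method of~\cite{OAIPD}. From that paper we take the passage to a determinant equation, the lift to a graph on primitive vectors carrying lists of primes, the separation conditions on its vertices, and the comparison with random projective lines. That method in turn has precedents in the work of Helfgott and Radziwi\l\l~\cite{HR} and Pilatte~\cite{Pilatte}. Hughes~\cite{Hughes} gives a short tensor product proof of the central moment bound, and we claim no novelty for our version of this bound (Section~\ref{ssec:random}).

The new points concern the shift. Our determinants are multiples of $N$ and are not small, so the graph lives on $N$ different lattices of index $N$ in $\Z^2$. We show that these are distributed as the random model requires (Section~\ref{ssec:indexN}). Also, the major arcs now involve all characters modulo $qN$ with $q$ small. We control them by a large values argument and the zero-free half-plane (Section~\ref{ssec:major}). Since the results of~\cite{OAIPD, Hughes} cannot be quoted in this setting, we prove everything we need from the method.

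The plan of the paper is as follows. Section~\ref{se:notation} collects auxiliary results. In Section~\ref{se:set-up} we state Theorem~\ref{th:general} and reduce it to bounds for two sums $\Sigma_1$ and $\Sigma_2$, which are the subjects of Sections~\ref{se:S1} and~\ref{se:S2}. Theorem~\ref{th:norm} is proved in Section~\ref{se:norm} and Theorem~\ref{th:divisor} in Section~\ref{se:divisor}. Finally, Section~\ref{se:minor} proves the minor arc estimate used in Section~\ref{se:S1}.

\section{Notation and auxiliary results}
\label{se:notation}
The letter $p$ always denotes a prime, $e(x)=e^{2\pi i x}$, and $\Vert x\Vert$ is the distance from a real $x$ to $\Z$. Inner products are conjugate linear in the first variable. Throughout, $N$ is large and
\[
L=\log N,\quad z=\exp(L^{1/2}),\quad U=N^{1/10},\quad P(z)=\prod_{p\leq z}p,\quad V=\prod_{p\leq z}\left(1-\frac1p\right).
\]
For positive integers $u$ we put
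\[
\rho(u)=\one_{(u,NP(z))=1},\qquad \Lambda^\sharp(u)=\frac{1}{V}\one_{(u,P(z))=1},\qquad \Delta(u)=\Lambda(u)\rho(u)-\Lambda^\sharp(u).
\]
Arithmetic functions vanish at non-positive integers.

\subsection{Sieve bounds}
We use the fundamental lemma in the following form, see~\cite[Lemma 6.3]{IK}.

\begin{lem}
\label{le:FL}
Let $\mathcal{N}$ be a finite multiset of integers of which $g(d)X+r_d$ are divisible by $d$, for each $d\mid P(z)$. Suppose that $g$ is multiplicative and $0\leq g(p)\leq\min\{1-1/C,C/p\}$. Then, for $s$ large in terms of $C$, the number of elements of $\mathcal{N}$ coprime to $P(z)$ is
\[
X\prod_{p\leq z}(1-g(p))\left(1+O_C(e^{-s})\right)+O\Bigg(\sum_{d\mid P(z),\ d\leq z^s}|r_d|\Bigg).
\]
\end{lem}

The next lemma is a special case of Pollack's theorem~\cite[Theorem 1.1]{Pollack}.

\begin{lem}
\label{le:Pollack}
Let $F$ be multiplicative with $0\leq F\leq\tau_k$. For each $p$ in a set $\mathcal{Q}$ of primes up to $N$, let $c_p$ be a non-zero residue class modulo $p$. Then
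\[
\sum_{\substack{n\leq N\\ n\not\equiv c_p\ (p)\text{ for all }p\in\mathcal{Q}}}F(n)\ll_k\frac NL\exp\Bigg(\sum_{p\leq N}\frac{F(p)}p-\sum_{p\in\mathcal{Q}}\frac1p\Bigg).
\]
\end{lem}

We also need the following case of Shiu's theorem~\cite{Shiu}: if $a\leq N^{1/2}$ and $(a,N)=1$, then
\begin{equation}
\label{eq:Shiu}
\sum_{u\leq 4N,\ u\equiv N\ (a)}\tau(u)^2\ll \frac{NL^3}{\varphi(a)}.
\end{equation}

\subsection{Character sums}
\begin{lem}[OpenAI~\cite{OAIQRH}]
\label{le:QRH}
No Dirichlet $L$-function, including the Riemann zeta function, has a zero in the half-plane $\Re s>7/8$.
\end{lem}

Let $\chi$ be a character modulo $q$ and let $x \geq 2$. By the usual contour integration (as in~\cite[Section 5.7]{IK}, with $7/8$ in place of $1/2$), Lemma~\ref{le:QRH} gives
\begin{equation}
\label{eq:muchi}
\sum_{m\leq x}\mu(m)\chi(m)\ll_\varepsilon x^{9/10}q^{\varepsilon}
\end{equation}
and, if $\chi$ is non-principal,
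\begin{equation}
\label{eq:pchi}
\sum_{p\leq x}\chi(p)\ll x^{7/8}\log^2(qx).
\end{equation}

\begin{lem}
\label{le:murho}
For $x\geq U$ and any character $\chi$ to a modulus at most $N^2$, we have
\begin{equation}
\label{eq:murho}
\sum_{m\leq x}\mu(m)\rho(m)\chi(m)\ll L^{O(1)}x^{1-1/(2\log z)}.
\end{equation}
Furthermore, uniformly for real $1\leq u\leq N$,
\begin{equation}
\label{eq:logsum}
\sum_{d\leq U}\frac{\mu(d)\rho(d)}{d}\log\frac ud=\frac1V+O\left(e^{-\sqrt L/30}\right).
\end{equation}
\end{lem}

\begin{proof}
We have $\mu\rho=\mu*\xi$, where $\xi$ is the indicator of the integers composed of primes dividing $NP(z)$. So the sum in~\eqref{eq:murho} is $\sum_n \xi(n)\chi(n)\sum_{m\leq x/n}\mu(m)\chi(m)$. By~\eqref{eq:muchi} the terms $n\leq x^{1/2}$ contribute $O(x^{24/25})$. By Rankin's trick the others contribute at most
\[
x^{1-1/(2\log z)}\prod_{p\mid NP(z)}\left(1-p^{-1+1/\log z}\right)^{-1}\ll L^{O(1)}x^{1-1/(2\log z)}.
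\]
The Dirichlet series of $\mu\rho$ is $\zeta(s)^{-1}\prod_{p\mid NP(z)}(1-p^{-s})^{-1}$. It vanishes at $s=1$, where its derivative is $V^{-1}(1+O(L/z))$. Hence~\eqref{eq:logsum} follows from~\eqref{eq:murho} by partial summation.
\end{proof}

\subsection{Points on modular hyperbolas}
\begin{lem}
\label{le:hyperbola}
Let $c$ and $q$ be positive integers coprime to $y\geq 2$, let $X\geq y/2$, and let $I\subseteq[0,y)$ be an interval. The number of pairs $(m,y^*)\in(X,2X]\times I$ with $my^*\equiv c\pmod y$, and with $m$ and $y^*$ in prescribed classes modulo $q$, is
\[
\frac{\varphi(y)X|I|}{y^2q^2}+O\left(Xy^{-1/3}\right).
\]
\end{lem}

\begin{proof}
Write $m=m_0+qm_1$ and $y^*=y_0+qy_1$, and split the range of $m_1$ into $O(X/y)$ intervals of length at most $y$. For each of them we complete the sums over $m_1$ and $y_1$ modulo $y$. The zero frequency gives the main term. As $cq$ is invertible modulo $y$, the frequency $(h,h')$ gives a Kloosterman sum of size at most $\tau(y)(h,h',y)^{1/2}y^{1/2}$, by Weil's bound~\cite[Corollary 11.12]{IK}. Thus the non-zero frequencies contribute $O(y^{1/2+\varepsilon})$ for each interval.
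\end{proof}

\section{Set-up and assumptions}
\label{se:set-up}
We need two things from $f$. It should be divisor-bounded, so that the Cauchy--Schwarz inequality costs only powers of $L$. It should also have a majorant which is not too small on the primes, so that the integers without prime factors in a long range carry little of its mass. Formally, we assume the following.

\begin{assump}
\label{as:f}
Let $k\in\mathbb{N}$ and $\delta,C_0>0$ be fixed. The multiplicative functions $f$ and $F$, which may depend on $N$, satisfy
\begin{enumerate}[({A}1)]
\item $|f|\leq F\leq\tau_k$;
\item $\displaystyle\sum_{y<p\leq y'}\frac{F(p)}p\geq\delta\log\frac{\log y'}{\log y}-C_0$ whenever $2\leq y<y'\leq N$.
\end{enumerate}
\end{assump}

Define
\[
\mathfrak{B}(N)=\frac{N}{\varphi(N)L}\exp\Bigg(\sum_{p\leq N,\ p\nmid N}\frac{F(p)}p\Bigg),
\]
so that $N\mathfrak{B}(N)$ is the usual sieve upper bound for $\sum_{p<N}F(N-p)\log p$. Note that $\mathfrak{B}(N)\geq 1/L$. Our general result reads as follows.

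\begin{thm}
\label{th:general}
Under Assumption~\ref{as:f} there is $c=c(k,\delta)>0$ such that
\[
\sum_{p<N}f(N-p)\log p=\sum_{n<N}f(n)\Lambda^\sharp(N-n)+O_{k,\delta,C_0}\left(N\mathfrak{B}(N)L^{-c}\right).
\]
\end{thm}

We make no attempt to optimize $c$, and fix once and for all
\begin{equation}
\label{eq:parameters}
B=k^2+6,\quad \ell=50B+500,\quad \eta=\frac1{200\ell^2},\quad Q=L^{B+9}.
\end{equation}
Implied constants may depend on $k$, $\delta$ and $C_0$. For $1\leq i\leq\ell$ let
\[
I_i=\left(\exp(L^{(2i-1)\eta}),\ \exp(L^{2i\eta})\right].
\]
We call $n$ \emph{marked} if it has a prime factor in every $I_i$, and we write
\[
\Sigma_1=\sum_{\substack{n<N,\ (n,N)=1\\ n\text{ marked}}}f(n)\Delta(N-n)\quad\text{and}\quad\Sigma_2=\sum_{\substack{n<N,\ (n,N)=1\\ n\text{ not marked}}}f(n)\Delta(N-n).
\]

The two sums in Theorem~\ref{th:general} differ by $\Sigma_1+\Sigma_2+O(NL^{-2})$. Indeed, proper prime powers and primes dividing $NP(z)$ contribute $O(N^{2/3})$. Also, if $(n,N)>1$ and $\Delta(N-n)\neq0$, then $n$ is divisible by one of the at most $L$ primes $p>z$ dividing $N$, and such $n$ contribute $O(NL^{k+2}/z)$. Hence it suffices to prove that
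\begin{equation}
\label{eq:claim}
\Sigma_1\ll NL^{-2}\quad\text{and}\quad\Sigma_2\ll N\mathfrak{B}(N)L^{-\delta\eta}+N^{2/3}.
\end{equation}

\section{Bounding $\Sigma_1$}
\label{se:S1}
Let $P_1,\dotsc,P_\ell$ satisfy $L^{(2i-1)\eta}\leq\log P_i\leq L^{2i\eta}$. Let $\cP_i$ be the set of primes in $(P_i,2P_i]$ not dividing $N$, and put
\[
\cP=\cP_1\cup\dotsb\cup\cP_\ell,\qquad \cA=\{p_1\dotsm p_\ell\colon p_i\in\cP_i\},\qquad A=P_1\dotsm P_\ell.
\]
The letters $a$ and $b$ will denote elements of $\cA$. We shall repeatedly use that $|\cP_i|\leq P_i$, that $A<a\leq2^\ell A$, and that
\begin{equation}
\label{eq:sizes}
\log A\leq L^{1/100},\qquad L=P_1^{o(1)},\qquad P_1\dotsm P_{i-1}=P_i^{o(1)}.
\end{equation}
In particular $P_\ell=A^{1-o(1)}$ and $A=z^{o(1)}$. Each $b$ shares a prime with $O(A/P_1)$ values of $a$.

\begin{prop}
\label{pr:variance}
For any complex numbers $|\gamma_a|\leq1$, we have
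\[
\sum_{h\geq1,\ (h,N)=1}\Bigg|\sum_{a\in\cA}\gamma_a\Delta(N-ah)\Bigg|^2\ll NAL^{-B}.
\]
\end{prop}

Let us first deduce the bound for $\Sigma_1$. Write $\nu_i(h)$ for the number of primes in $I_i$ dividing $h$. If no prime in $\bigcup_iI_i$ divides $n$ twice, then
\[
f(n)\one_{n\text{ marked}}=\sum_{\substack{n=p_1\dotsm p_\ell h\\ p_i\in I_i}}f(p_1)\dotsm f(p_\ell)\frac{f(h)}{\prod_i(1+\nu_i(h))}.
\]
For the remaining $n$ both sides are $O(L^\ell\tau_k(n))$, so we may use this formula for all $n$ with an error $O(NL^{O(1)}\exp(-L^\eta))$. We split the $p_i$ dyadically into $O(L)$ boxes. By the Cauchy--Schwarz inequality and Proposition~\ref{pr:variance}, each box contributes
\[
\ll\Bigg(\sum_{h\leq N/A}\tau_k(h)^2\Bigg)^{1/2}\left(NAL^{-B}\right)^{1/2}\ll NL^{(k^2-B)/2}=NL^{-3}.
\]
This gives the first claim in~\eqref{eq:claim}.

We turn to Proposition~\ref{pr:variance}. In the rest of this section a quantity is \emph{negligible} if it is $O(NAL^{-C})$ for every fixed $C$. The numbers $u=N-ah$ are coprime to $N$, and $\Lambda\rho=(\mu\rho)*(\rho\log)$. Hence
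\begin{equation}
\label{eq:decomp}
\Delta(u)=\Delta_{\mathrm{I}}(u)+\sum_{\substack{my=u\\ m>U,\ y>z}}\mu(m)\rho(m)\rho(y)\log y,
\end{equation}
where
\[
\Delta_{\mathrm{I}}(u)=\one_{(u,P(z))=1}\sum_{d\mid u,\ d\leq U}\lambda_d(u),\qquad \lambda_d(u)=\mu(d)\rho(d)\log\frac ud-\frac{\one_{d=1}}V.
\]
We treat the two terms in~\eqref{eq:decomp} separately, dropping the condition $(h,N)=1$ and expanding the square. Both terms are $O(L^2\tau(u))$, so by~\eqref{eq:Shiu} the $O(A^2/P_1)$ pairs with $(a,b)>1$ always make a negligible contribution.

\subsection{The type I sum}
Fix coprime $a$ and $b$, and let $I=[1,(N-1)/\max\{a,b\}]$. Let $d,d'\leq U$ be coprime to $NP(z)$, and consider the conditions
\begin{equation}
\label{eq:dd}
d\mid N-ah,\qquad d'\mid N-bh,\qquad \big((N-ah)(N-bh),P(z)\big)=1.
\end{equation}
If $(d,d')>1$ there are no solutions, since a common prime factor would divide $(b-a)N$, while $0<|b-a|<z$. Otherwise the first two conditions put $h$ in one class modulo $dd'$. By Lemma~\ref{le:FL} with $z^s=U$, the number of solutions of~\eqref{eq:dd} in any interval $I'\subseteq I$ is then
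\[
\frac{G|I'|}{dd'}+O\left(\frac{N}{Add'}e^{-\sqrt L/10}\right),
\]
where $G\in[0,1]$ depends only on $a$, $b$ and $N$. The functions $\lambda_d$ are monotonic and $O(L)$ on $[1,N]$, and the sum of $1/(dd')$ over the non-coprime pairs is $O(L^2/z)$. Partial summation therefore shows that $\sum_{h\in I}\Delta_{\mathrm{I}}(N-ah)\Delta_{\mathrm{I}}(N-bh)$ equals
\[
G\int_I\Bigg(\sum_{d\leq U}\frac{\lambda_d(N-ax)}d\Bigg)\Bigg(\sum_{d'\leq U}\frac{\lambda_{d'}(N-bx)}{d'}\Bigg)dx+O\left(\frac NAL^4e^{-\sqrt L/10}\right).
\]
By~\eqref{eq:logsum} each bracket is $O(e^{-\sqrt L/30})$. Summing over $a$ and $b$, we see that the contribution of $\Delta_{\mathrm{I}}$ is negligible.

\subsection{The type II sums}
\label{ssec:typeII}
We split the second term of~\eqref{eq:decomp} dyadically into $O(L^2)$ convolutions $w=\alpha*\beta$. Naming the longer factor $\alpha$, we may assume that
\begin{equation}
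\label{eq:alphabeta}
\begin{gathered}
\text{$\alpha$ and $\beta$ are supported on integers coprime to $NP(z)$ in $(X,2X]$ and $(Y,2Y]$},\\
z\leq Y\leq X,\qquad XY\leq N,\qquad |\alpha|,|\beta|\ll L.
\end{gathered}
\end{equation}
Thus $w$ is supported on $[1,4N]$ and $\Vert w\Vert_2^2\ll NL^7$. One of the two factors is $\mu\rho$ on a dyadic interval above $U$, so Lemma~\ref{le:murho} gives
\begin{equation}
\label{eq:wchi}
\sum_{u>x}w(u)\chi(u)\ll Ne^{-\sqrt L/30}
\end{equation}
for all $x$ and all characters $\chi$ to moduli at most $N^2$.

We extend the sum over $h$ to all of $\Z$. For coprime $a$ and $b$, there is an integer $h$ with $u=N-ah$ and $u'=N-bh$ if and only if $bu-au'=(b-a)N$. Accordingly, we define
\[
T(\theta)=\sum_{(a,b)=1}\gamma_a\overline{\gamma_b}\sum_{bu\equiv au'\ (N)}w(u)\overline{w(u')}\,e(\theta(t-b+a)),\qquad t=\frac{bu-au'}N.
\]
By the triangle inequality in $\ell^2$, Proposition~\ref{pr:variance} will follow once we show that
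\begin{equation}
\label{eq:Tclaim}
\int_{\R/\Z}T(\theta)\,d\theta\ll NAL^{-B-4}.
\end{equation}
Let $\mathfrak{M}$ be the set of $\theta\in\R/\Z$ with $|\theta-r/q|\leq2Q/A$ for some $r\in\Z$ and $q\leq Q$. It has measure at most $4Q^3/A$. Let $\mathfrak{m}$ be its complement. The following estimate, which uses only~\eqref{eq:alphabeta}, is proved in Section~\ref{se:minor}.

\begin{prop}
\label{pr:minor}
We have $\int_{\mathfrak{m}}T(\theta)\,d\theta\ll NAL^5/Q$.
\end{prop}

By the choice of $Q$, this is acceptable for~\eqref{eq:Tclaim}.

\subsection{The major arcs}
\label{ssec:major}
It remains to show that $T(\theta)\ll NA^2L^{-C}$ on $\mathfrak{M}$, for every fixed $C$. We may drop the condition $(a,b)=1$, at a cost of $O(A^2\Vert w\Vert_2^2/P_1)$. Write $\theta=r/q+\zeta$ with $q\leq Q$ and $|\zeta|\leq2Q/A$, and note that $a,b,u,u'$ are all coprime to $qN$.

We first separate the variables. If $bu\equiv au'\pmod N$, then $au'\equiv(1+jN)bu\pmod{qN}$ for exactly one $j$ modulo $q$, and $t\equiv-jbu\pmod q$. After we fix $j$ and the class of $u$ modulo $q$, the factor $e(rt/q)$ depends only on $b$. Next $e(\zeta t)=e(\zeta bu/N)e(-\zeta au'/N)$, where
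\[
e(\zeta bu/N)=1+\int_0^{4N}\frac{2\pi i\zeta b}N\,e(\zeta bx/N)\one_{u>x}\,dx,
\]
and similarly for the other factor. Hence $T(\theta)$ is a linear superposition, of total mass $O(Q^4)$, of sums
\[
T'=\sum_{au'\equiv(1+jN)bu\ (qN)}\gamma'_a\gamma''_b\,w_1(u)\overline{w_2(u')}.
\]
Here $|\gamma'_a|,|\gamma''_b|\leq1$, and $w_1,w_2$ are restrictions of $w$ to a half-line and possibly to a reduced class modulo $q$. Put $G(\chi)=\sum_a\gamma'_a\chi(a)$ and $S_i(\chi)=\sum_uw_i(u)\overline{\chi(u)}$. By orthogonality,
\[
|T'|\leq\frac{A}{\varphi(qN)}\sum_{\chi\ (qN)}|G(\chi)||S_1(\chi)||S_2(\chi)|.
\]

Let $\varepsilon$ be an arbitrary fixed negative power of $L$, and let $\mathcal{E}$ be the set of $\chi$ with $|G(\chi)|>\varepsilon A$. By Parseval's identity the characters outside $\mathcal{E}$ contribute $O(\varepsilon A^2NL^7)$. For non-principal $\chi$ modulo $qN$, applying~\eqref{eq:pchi} to the primes in $\cP_1$ gives $\sum_{a\in\cA}\chi(a)\ll AP_1^{-1/10}$. Thus the Hal\'asz--Montgomery inequality yields
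\[
|\mathcal{E}|\varepsilon^2A^2\leq\sum_a|\gamma'_a|^2\cdot\max_{\chi\in\mathcal{E}}\sum_{\chi'\in\mathcal{E}}\Bigg|\sum_{a\in\cA}\chi(a)\overline{\chi'(a)}\Bigg|\ll A^2\left(1+|\mathcal{E}|P_1^{-1/10}\right),
\]
and so $|\mathcal{E}|\ll\varepsilon^{-2}$. By~\eqref{eq:wchi} we have $S_i(\chi)\ll Ne^{-\sqrt L/30}$ for every $\chi$. Therefore $\mathcal{E}$ contributes $O(\varepsilon^{-2}A^2NLe^{-\sqrt L/15})$. This gives the required bound for $T(\theta)$, and completes the proof of Proposition~\ref{pr:variance}, given Proposition~\ref{pr:minor}.

\section{Bounding $\Sigma_2$}
\label{se:S2}
Here we sieve the variable $N-n$ from above, retaining the weight on $n$. Let $F_i$ be the restriction of $F$ to the integers that are coprime to $N$ and have no prime factor in $I_i$. It is multiplicative, and
\[
|\Sigma_2|\leq\sum_{i=1}^\ell\sum_{n<N}F_i(n)\left(\Lambda(N-n)+\Lambda^\sharp(N-n)\right).
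\]
Since $\sum_{p\in I_i,\,p\mid N}1/p\ll1$, Assumption (A2) gives
\[
\sum_{p\in I_i,\ p\nmid N}\frac{F(p)}p\geq\delta\eta\log L-O(1).
\]
For $2\leq x\leq N$, we apply Lemma~\ref{le:Pollack} with $\mathcal{Q}=\{p\leq x\colon p\nmid N\}$ and $c_p=N$. This gives
\[
\sum_{\substack{n<N\\ p\mid N-n\implies p>x}}F_i(n)\ll\frac{N\mathfrak{B}(N)L^{-\delta\eta}}{\log x}.
\]
We take $x=z$ for $\Lambda^\sharp$ and $x=N^{1/2}$ for $\Lambda$. In the latter case the terms for which $N-n$ is at most $N^{1/2}$, or is a proper prime power, contribute $O(N^{2/3})$. This proves the second claim in~\eqref{eq:claim}, and with it Theorem~\ref{th:general}.

\section{Norms and the proof of Theorem~\ref{th:norm}}
\label{se:norm}
In this section implied constants may depend on $K$. Let $r_{\mathcal{C}}(n)$ be the number of integral ideals in $\mathcal{C}$ of norm $n$.

\subsection{The singular series}
The polynomial $\Phi$ has integer coefficients, since up to sign $\Phi(\alpha)$ is the determinant of multiplication by $\alpha$ as a map $\mathcal{O}_K\to\mathfrak{b}$. Thus $g$ is well defined and multiplicative. Given $p$, choose $\alpha_0\in\mathfrak{b}$ with $\alpha_0\mathfrak{b}^{-1}$ coprime to $p$. Multiplication by $\alpha_0$ identifies $\mathcal{O}_K/p\mathcal{O}_K$ with $\mathfrak{b}/p\mathfrak{b}$, and $\Phi(\alpha_0\beta)=\Phi(\alpha_0)\Nm(\beta)$ with $p\nmid\Phi(\alpha_0)$. Hence the proportion of $\alpha$ with $p\nmid\Phi(\alpha)$ is
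\[
\delta_p=\prod_{\mathfrak{p}\mid p}\left(1-\frac1{\Nm(\mathfrak{p})}\right)=\left(1-\frac1p\right)^{r_K(p)}\left(1+O(p^{-2})\right).
\]
If $p\mid N$, then $1-g(p)=\delta_p$. If $p\nmid N$, then $1-g(p)\geq p^{-k}$ because $\Phi(0)=0$. If moreover $p$ is unramified, the norm $(\mathcal{O}_K/p\mathcal{O}_K)^\times\to\mathbb{F}_p^\times$ is surjective, so that $g(p)=\delta_p/(p-1)=1/p+O(p^{-2})$.

It follows that $g$ satisfies the hypothesis of Lemma~\ref{le:FL}, that the product $\mathfrak{S}_{\mathcal{C}}(N)$ converges, and that
\begin{equation}
\label{eq:singular}
\mathfrak{S}_{\mathcal{C}}(N)\asymp\prod_{p\mid N}\left(1-\frac1p\right)^{r_K(p)-1}\gg(\log L)^{1-k}.
\end{equation}
The primes $p>z$ contribute a factor $1+O(L/z)$ to $\mathfrak{S}_{\mathcal{C}}(N)$.

\subsection{The asymptotic formula}
The function $r_{\mathcal{C}}$ is a linear combination of the multiplicative functions $n\mapsto\sum_{\Nm(\mathfrak{a})=n}\chi(\mathfrak{a})$, where $\chi$ runs over the characters of the narrow class group. These are bounded by $F=r_K\leq\tau_k$. By the prime ideal theorem, $\sum_{p\leq y}r_K(p)/p=\log\log y+O(1)$. So Assumption~\ref{as:f} holds with $\delta=1$, and $\mathfrak{B}(N)\asymp\mathfrak{S}_{\mathcal{C}}(N)$ by~\eqref{eq:singular}. Theorem~\ref{th:general} now gives
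\begin{equation}
\label{eq:rC}
\sum_{p<N}r_{\mathcal{C}}(N-p)\log p=\sum_{n<N}r_{\mathcal{C}}(n)\Lambda^\sharp(N-n)+O\left(\mathfrak{S}_{\mathcal{C}}(N)NL^{-c}\right).
\end{equation}

The integral ideals in $\mathcal{C}$ are the ideals $\alpha\mathfrak{b}^{-1}$ with $\alpha\in\mathfrak{b}$ totally positive, taken modulo totally positive units. We choose these $\alpha$ in the usual fundamental cone, whose part of norm at most $1$ is bounded and has Lipschitz boundary (see~\cite[Chapter VI]{Lang}). For $d\leq N^{1/k}$, each coset of $d\mathfrak{b}$ in $\mathfrak{b}$ contains
\[
\frac{\kappa_K}{h_K^+}\cdot\frac N{d^k}+O\left(\frac{N^{1-1/k}}{d^{k-1}}\right)
\]
points of the cone with $\Phi(\alpha)<N$. Summing over the relevant cosets, we obtain
\[
\sum_{n<N,\ d\mid N-n}r_{\mathcal{C}}(n)=\frac{\kappa_K}{h_K^+}g(d)N+O\left(dN^{1-1/k}\right).
\]
By Lemma~\ref{le:FL} with $z^s=N^{1/(4k)}$, the sum on the right of~\eqref{eq:rC} is therefore
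\[
\frac{\kappa_K}{h_K^+}\mathfrak{S}_{\mathcal{C}}(N)N\left(1+O(1/L)\right).
\]

It remains to remove the weight $\log p$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:smallp}
\sum_{p\leq NL^{-B}}\tau_k(N-p)\ll NL^{(k^2-B)/2}=NL^{-3},
\end{equation}
and for the other primes $\log p=L+O(\log L)$. This proves the asymptotic formula. The last assertion of Theorem~\ref{th:norm} is the case of the trivial class.

\section{Proof of Theorem~\ref{th:divisor}}
\label{se:divisor}
We apply Theorem~\ref{th:general} with $f=F=\tau_k$, for which $\mathfrak{B}(N)\asymp\mathfrak{S}_k(N)L^{k-1}$ and $\mathfrak{S}_k(N)\gg(\log L)^{1-k}$. In view of~\eqref{eq:smallp}, it suffices to show that the number of $(x_1,\dotsc,x_k)\in\mathbb{N}^k$ with $x_1\dotsm x_k<N$ and $(N-x_1\dotsm x_k,P(z))=1$ is
\begin{equation}
\label{eq:tuples}
V\mathfrak{S}_k(N)\frac{NL^{k-1}}{(k-1)!}\left(1+O(L^{-1/5})\right).
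\end{equation}

Put $X_0=\exp(L^{3/4})$, and consider first the tuples with some $x_i\leq X_0$. Apart from $O(N^{2/3})$ tuples, the largest coordinate exceeds $N^{1/(2k)}$. We fix the other coordinates, with product $n$, and sieve the largest one by the primes $p\leq z$ not dividing $n$. This leaves $O(VN(\log L)/n)$ choices. In total we get $O(VNL^{k-2+3/4}\log L)$, which is acceptable.

We cover the remaining tuples by boxes $\prod_i(X_i,(1+1/L)X_i]$, where each $X_i$ is $X_0$ times a non-negative power of $1+1/L$. Let $g(d)$ now be the density of solutions of $x_1\dotsm x_k\equiv N\pmod d$, so that $g(p)=1-(1-1/p)^k$ for $p\mid N$ and $g(p)=p^{-1}(1-1/p)^{k-1}$ otherwise. For $d\leq X_0^{1/4}$, a box of volume $\mathcal{V}$ contains $\mathcal{V}(g(d)+O(dL/X_0))$ solutions. By Lemma~\ref{le:FL} with $z^s=X_0^{1/4}$, it contains $\mathcal{V}V\mathfrak{S}_k(N)(1+O(1/L))$ tuples with $(N-x_1\dotsm x_k,P(z))=1$. The boxes contained in the region $x_1\dotsm x_k<N$ have total volume
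\[
\frac{NL^{k-1}}{(k-1)!}\left(1+O(L^{-1/4})\right),
\]
and so do the boxes meeting it. This proves~\eqref{eq:tuples}.

\section{The minor arcs}
\label{se:minor}
We now prove Proposition~\ref{pr:minor}. Put
\[
J=\lfloor L^{1/10}\rfloor,\qquad R=J^2,\qquad \cK(j)=\int_{\mathfrak{m}}e(j\theta)\,d\theta.
\]
By~\eqref{eq:parameters} we have $J^{\ell-2}\geq Q^5$. The function $\cK$ is real and even, $|\cK|\leq1$, and
\begin{equation}
\label{eq:kernel}
|\cK(j)|\leq\one_{j=0}+4Q^3/A\qquad(j\in\Z).
\end{equation}
Let $\psi$ be the even trapezoidal function which equals $1$ on $[-2^{\ell+2},2^{\ell+2}]$ and vanishes outside $[-2^{\ell+3},2^{\ell+3}]$. Then $\widehat\psi(\zeta)\ll\min\{1,\zeta^{-2}\}$, and $\psi(t/A)=1$ for all $t$ occurring in $T(\theta)$.

We shall express the minor arc integral as a quadratic form on a graph. In Sections~\ref{ssec:graph}--\ref{ssec:random} we study this graph on an abstract lattice, with divisibility replaced by random conditions. We return to the integers in Sections~\ref{ssec:indexN} and~\ref{ssec:end}.

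\subsection{The graph}
\label{ssec:graph}
Let $\Gamma$ be a lattice of rank two, let $\det$ be the determinant with respect to a fixed basis, and let $H\colon\Gamma\to\R$ be linear. A \emph{vertex} is a primitive $v\in\Gamma$ with $1<H(v)\leq2$. For each vertex we choose $v^*$ with $\det(v,v^*)=1$ and put $\xi(v)=H(v^*)/H(v)$. Modulo $1$, this does not depend on the choice. Any vertex $v'$ can be written as
\begin{equation}
\label{eq:coords}
v'=rv+nv^*,\qquad n=\det(v,v'),\qquad \tfrac12<r+n\xi(v)<2,
\end{equation}
and $v'$ is determined by $v$ and $n$. Put $\sigma_v(v')=\det(v,v')/H(v')$. From the identity
\[
H(v)\det(v_1,v_2)=H(v_1)\det(v,v_2)-H(v_2)\det(v,v_1)
\]
we obtain, for all vertices $v,v_1,v_2$,
\begin{equation}
\label{eq:slopes}
\tfrac14|\det(v_1,v_2)|\leq|\sigma_v(v_1)-\sigma_v(v_2)|\leq2|\det(v_1,v_2)|.
\end{equation}
We write $[v]_p$ for the line spanned by $v$ in $\Gamma/p\Gamma$. Thus $[v]_p=[v']_p$ if and only if $p\mid\det(v,v')$.

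Let $\cD$ and $\cM$ be the sets of squarefree products of primes in $\cP$ having respectively $J$ and $J+1$ factors from each $\cP_i$. A \emph{state} is a pair $s=(v,M)$ of a vertex and an element of $\cM$.

\begin{defn}
\label{def:good}
The state $(v,M)$ is \emph{good} if
\[
\left\Vert\left(\frac{cM}b-\frac{c'M}{b'}\right)\xi(v)\right\Vert>A^{-1/2}
\]
for all $b,b'\in\cA$ dividing $M$ and all integers $0\leq c,c'\leq A^{1/10}$ with $c/b\neq c'/b'$. Otherwise it is \emph{bad}.
\end{defn}

For fixed $M$, the bad values of $\xi(v)\in\R/\Z$ have measure $O(J^{2\ell}A^{1/5-1/2})=O(A^{-1/4})$. Taking $c'=0$, we see that if $(v,Db)$ is good, where $D\in\cD$, then
\begin{equation}
\label{eq:nondeg}
\Vert cD\xi(v)\Vert>A^{-1/2}\qquad(1\leq c\leq A^{1/10}).
\end{equation}

An \emph{edge} is a pair of states $s=(v,Db)$ and $s'=(v',Da)$ with $D\in\cD$, $(a,b)=1$ and $D\mid\det(v,v')$. Its weight is
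\[
W_0(s,s')=\gamma_a\overline{\gamma_b}\,\psi(t/A)\,\cK(t-b+a),\qquad t=\det(v,v')/D,
\]
and $W_0$ vanishes on all other pairs. Let $W(s,s')$ equal $W_0(s,s')$ if both states are good, and $0$ otherwise. The matrices $W_0$ and $W$ are Hermitian. An edge from $s$ is determined by $(b,a,t)$, and there are $(J+1)^\ell$ choices for $b$. Since $\sum_a1/a\leq1$, the bound~\eqref{eq:kernel} gives
\begin{equation}
\label{eq:rowsum}
\sum_{s'}\frac{|W_0(s,s')|}a\ll J^\ell Q^3.
\end{equation}

A \emph{configuration} $\omega=(\omega_p)_{p\in\cP}$ is a choice of a line $\omega_p\subset\Gamma/p\Gamma$ for each $p$. The state $(v,M)$ is \emph{allowed} if $\omega_p=[v]_p$ for all $p\mid M$. We let $W_\omega$ be the restriction of $W$ to the allowed states.

\subsection{Two geometric lemmas}
The first lemma provides the cancellation on the minor arcs.

\begin{lem}
\label{le:bilinear}
Let $D\in\cD$ and $\theta\in\mathfrak{m}$. Consider the matrix indexed by the vertices satisfying~\eqref{eq:nondeg}, whose $(v,v')$ entry is $\psi(t/A)e(\theta t)$ if $t=\det(v,v')/D$ is an integer, and $0$ otherwise. Its operator norm is $O(AL/Q)$.
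\end{lem}

\begin{proof}
The relation $D\mid\det(v,v')$ is an equivalence relation on vertices, so we may restrict to the class of one vertex $v_0$. This class lies in the lattice $\Gamma'=\Z v_0+D\Gamma$, on which $t(v,v')=\det(v,v')/D$ is the determinant. We split the class into blocks according to which interval $[jA,(j+1)A)$ contains $\sigma_{v_0}(v)/D$. By~\eqref{eq:slopes}, each block has $O(A)$ elements and interacts with $O(1)$ blocks. It is thus enough to treat one pair of interacting blocks.

Let $v_1$ be a vertex in one of the two blocks, and define a norm on $\Gamma'\otimes\R$ by
\[
|rv_1+nDv_1^*|=\max\{|n|/A,\ |r+nD\xi(v_1)|\}.
\]
By~\eqref{eq:coords} and~\eqref{eq:slopes}, all vertices of the two blocks have norm $O(1)$. By~\eqref{eq:nondeg}, every non-zero vector of $\Gamma'$ has norm at least $Q/A$. By Minkowski's theorem, $\Gamma'$ has a basis $e_1,e_2$ with $|e_1||e_2|\asymp1/A$. In this basis our vertices have coordinates $|x_i|\leq X_i$, where $X_i\asymp1/|e_i|$. Hence $X_1X_2\asymp A$ and $1\ll X_i\ll A/Q$, and we have $t=\pm(x_1x_2'-x_2x_1')$.

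Write $\psi(t/A)e(\theta t)=\int\widehat\psi(\zeta)e(\theta't)\,d\zeta$ with $\theta'=\theta+\zeta/A$. The range $|\zeta|>Q$ contributes $O(A/Q)$ trivially. For $|\zeta|\leq Q$, take a reduced fraction with $|\theta'-r/q|\leq Q/(qA)$ and $q\leq A/Q$. Since $\theta\in\mathfrak{m}$, we have $q>Q$. The matrix $(e(\theta't))$ is a submatrix of the tensor product of two matrices of the form $(e(\pm\theta'mn))_{|m|\leq X_1,|n|\leq X_2}$, up to transposition. By Vinogradov's bilinear estimate (see~\cite[Section 13.5]{IK}), each of these has squared norm
\[
\ll(X_1X_2/q+X_1+X_2+q)L\ll AL/Q.\qedhere
\]
\end{proof}

The second lemma shows that few edges lead to a given line.

\begin{lem}
\label{le:return}
Let $s=(v,M)$ be good, let $p\in\cP_i$, and let $x$ be a line in $\Gamma/p\Gamma$. Then, writing $a=p_1\dotsm p_\ell$ with $p_j\in\cP_j$,
\[
\sum_{\substack{s'\colon p_i=p\\ [v']_p=x}}\frac{|W_0(s,s')|}{p_{i+1}\dotsm p_\ell}\ll1.
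\]
\end{lem}

\begin{proof}
We may assume that $p\nmid M$, and we treat the two terms of~\eqref{eq:kernel} in turn. Fix $a$ and $b$. Two distinct choices of $v'$ have determinant a non-zero multiple of $pD$, so by~\eqref{eq:slopes} there are $O(A/p)$ choices with $t\ll A$. Thus the term $4Q^3/A$ contributes $O(J^\ell Q^3P_1\dotsm P_{i-1}/P_i)$, which is $O(1)$ by~\eqref{eq:sizes}.

Now consider the edges with $t=b-a$. In~\eqref{eq:coords} we then have $n=M-Ma/b\equiv M\not\equiv0\pmod p$. Let $(a,b)$ and $(a',b')$ give two such edges, with coordinates $(r,n)$ and $(r',n')$. As both lead to the line $x$, we have $r\equiv r'\pmod p$. Dividing $|r-r'+(n-n')\xi(v)|<2$ by $p$, we obtain
\begin{equation}
\label{eq:sameline}
\left\Vert\left(\frac ap\cdot\frac Mb-\frac{a'}p\cdot\frac M{b'}\right)\xi(v)\right\Vert<\frac2p.
\end{equation}
If $i=\ell$, then $a/p$ and $a'/p$ are at most $A^{1/10}$, and $2/p<A^{-1/2}$. Since $s$ is good, we get $a/b=a'/b'$. Both fractions are reduced, so there is at most one edge.

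If $i<\ell$, we fix $b$ and $c=a/(pp_\ell)=A^{o(1)}$, and put $\vartheta=cD\xi(v)$. By~\eqref{eq:sameline}, any two possible values of $p_\ell$ differ by an integer $j$ with $|j|\leq P_\ell$ and $\Vert j\vartheta\Vert<2/p$. Take a reduced fraction with $|\vartheta-r_0/q|\leq1/(qA^{1/2})$ and $q\leq A^{1/2}$. By~\eqref{eq:nondeg} we have $cq>A^{1/10}$, and so $p<q<P_\ell$. Among any $q$ consecutive integers $j$, only $O(q/p)$ satisfy $\Vert j\vartheta\Vert<2/p$. Hence there are $O(P_\ell/p)$ values of $p_\ell$. Summing over $b$ and $c$ gives $O(J^\ell P_1\dotsm P_{i-1}/P_i)=O(1)$.
\end{proof}

\subsection{Random configurations}
\label{ssec:random}
\begin{prop}
\label{pr:model}
Let the $\omega_p$ be independent random lines, each line of $\Gamma/p\Gamma$ having probability in $(0,1/p]$. There is a constant $C\geq1$, depending only on $\ell$, such that for every state $s_0$
\[
\E\left[W_\omega^{2R}(s_0,s_0)\ \middle|\ s_0\text{ is allowed}\right]\leq\left(CJ^\ell L/Q\right)^{2R}.
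\]
\end{prop}

\begin{proof}
For a squarefree product $d$ of primes in $\cP$, let $\pi_d(v)\leq1/d$ be the probability that $\omega_p=[v]_p$ for all $p\mid d$. Let $\E_d$ denote averaging over the $\omega_p$ with $p\mid d$, and put $\partial_p=1-\E_p$. A function $f$ of $\omega$ has \emph{degree at most $j$} if it is a sum of functions each depending on at most $j$ of the $\omega_p$. By the orthogonal (Hoeffding) decomposition of $L^2$ of a product space, such a function satisfies
\begin{equation}
\label{eq:influence}
\sum_{p\in\cP}\Vert\partial_pf\Vert^2\leq j\Vert f\Vert^2.
\end{equation}

Let $\mathcal{H}_j$ be the space of finitely supported families $\mathbf{f}=(F_s)$ of random variables of the form
\[
F_s=\pi_M(v)^{-1/2}\,\one_{s\text{ allowed}}\,f_s,\qquad s=(v,M),
\]
where $f_s$ has degree at most $j$ and does not depend on the $\omega_p$ with $p\mid M$. We give it the norm $\Vert\mathbf{f}\Vert^2=\sum_s\E|F_s|^2=\sum_s\Vert f_s\Vert^2$. Define $(\mathbf{W}\mathbf{f})_s=\sum_{s'}W_\omega(s,s')F_{s'}$. On an edge, if $s$ is allowed, then whether $s'$ is allowed depends only on the $\ell$ variables $\omega_p$ with $p\mid a$. Hence $\mathbf{W}$ maps $\mathcal{H}_j$ into $\mathcal{H}_{j+\ell}$. We shall prove that
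\begin{equation}
\label{eq:formbound}
|\langle\mathbf{f},\mathbf{W}\mathbf{g}\rangle|\ll J^\ell L/Q\qquad\text{for all unit vectors }\mathbf{f},\mathbf{g}\in\mathcal{H}_{R\ell}.
\end{equation}
This suffices. Indeed, let $\mathbf{f}\in\mathcal{H}_0$ have $f_{s_0}=1$ and all other components zero. The expectation in the proposition is $\Vert\mathbf{W}^R\mathbf{f}\Vert^2$, and we can apply~\eqref{eq:formbound} $R$ times.

Let $\cT_{d,v}f$ be $\pi_d(v)^{1/2}$ times the function obtained from $f$ by setting $\omega_p=[v]_p$ for all $p\mid d$. Thus $\Vert\cT_{d,v}f\Vert^2=\E[|f|^2\prod_{p\mid d}\one_{\omega_p=[v]_p}]$. On an edge we have $[v]_p=[v']_p$ for $p\mid D$, and therefore
\begin{equation}
\label{eq:form}
\langle\mathbf{f},\mathbf{W}\mathbf{g}\rangle=\sum_{s,s'}W(s,s')\,\langle\cT_{a,v'}f_s,\ \cT_{b,v}g_{s'}\rangle.
\end{equation}
We may assume that $f_s=g_s=0$ for bad $s$. With $a=p_1\dotsm p_\ell$, we decompose
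\[
\cT_{a,v'}f_s=\pi_a(v')^{1/2}\E_af_s+\mathcal{R}(s,s'),\qquad \mathcal{R}(s,s')=\sum_{i=1}^\ell\cT_{a,v'}\E_{p_{i+1}\dotsm p_\ell}\partial_{p_i}f_s.
\]
By~\eqref{eq:rowsum},
\begin{equation}
\label{eq:fresh}
\sum_{s'}|W(s,s')|\,\pi_a(v')\Vert\E_af_s\Vert^2\ll J^\ell Q^3\Vert f_s\Vert^2.
\end{equation}
By independence and Jensen's inequality, the $i$th term of $\mathcal{R}(s,s')$ has squared norm at most
\[
\frac1{p_{i+1}\dotsm p_\ell}\,\E\left[|\partial_{p_i}f_s|^2\one_{\omega_{p_i}=[v']_{p_i}}\right].
\]
We group the edges according to $p=p_i$ and $x=[v']_p$. Lemma~\ref{le:return} and~\eqref{eq:influence} give
\begin{equation}
\label{eq:old}
\sum_{s'}|W(s,s')|\,\Vert\mathcal{R}(s,s')\Vert^2\ll\sum_p\sum_x\E\left[|\partial_pf_s|^2\one_{\omega_p=x}\right]\ll R\Vert f_s\Vert^2.
\end{equation}
The same decomposition and bounds apply to $\cT_{b,v}g_{s'}$, with the edge reversed. By the Cauchy--Schwarz inequality,~\eqref{eq:fresh} and~\eqref{eq:old}, the terms of~\eqref{eq:form} involving at least one remainder contribute
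\[
\ll(RJ^\ell Q^3)^{1/2}+R\ll J^\ell/Q.
\]

Since $f_s$ does not depend on the primes dividing $b$, nor $g_{s'}$ on those dividing $a$, we have $\langle\E_af_s,\E_bg_{s'}\rangle=\langle f_s,g_{s'}\rangle$. So what is left of~\eqref{eq:form} is
\[
\sum_{D\in\cD}\ \sum_{\substack{(ab,D)=1\\ (a,b)=1}}\ \sum_{\substack{v,v'\\ D\mid\det(v,v')}}\gamma_a\overline{\gamma_b}\,\psi(t/A)\cK(t-b+a)\,\pi_a(v')^{1/2}\pi_b(v)^{1/2}\langle f_{(v,Db)},g_{(v',Da)}\rangle.
\]
By~\eqref{eq:kernel} and the Cauchy--Schwarz inequality, dropping the condition $(a,b)=1$ changes this by $O(J^\ell Q^3/P_1)$, which is acceptable. Put
\[
\widehat f_{D,v}(\theta)=\sum_{(b,D)=1}\gamma_b\,\pi_b(v)^{1/2}e(\theta b)f_{(v,Db)},
\]
and define $\widehat g_{D,v}$ in the same way. These vanish unless $v$ satisfies~\eqref{eq:nondeg}. Our sum becomes
\[
\sum_{D\in\cD}\int_{\mathfrak{m}}\ \sum_{\substack{v,v'\\ D\mid\det(v,v')}}\psi(t/A)e(\theta t)\,\langle\widehat f_{D,v}(\theta),\widehat g_{D,v'}(\theta)\rangle\,d\theta.
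\]
By Parseval's identity,
\[
\sum_{D,v}\int_{\R/\Z}\Vert\widehat f_{D,v}(\theta)\Vert^2d\theta\leq\frac{(J+1)^\ell}A,
\]
and likewise for $g$. Applying Lemma~\ref{le:bilinear} for each $D$, $\theta$ and $\omega$, and then the Cauchy--Schwarz inequality, we obtain~\eqref{eq:formbound}.
\end{proof}

\subsection{Lattices of index $N$}
\label{ssec:indexN}
For each $\lambda$ modulo $N$, let
\[
\Gamma_\lambda=\{(x_1,x_2)\in\Z^2\colon x_1\equiv\lambda x_2\ (N)\}.
\]
On this lattice we take $\det$ to be the usual determinant divided by $N$, and $H(x_1,x_2)=x_2/Y$. We let $\omega_p$ be given by $x_1\equiv0\pmod p$, which is a line because $p\nmid N$. Thus $((x_1,x_2),M)$ is allowed exactly when $M\mid x_1$. Let $\mathcal{W}_0$ and $\mathcal{W}$ be the direct sums over $\lambda$ of the restrictions of $W_0$ and $W$ to the allowed states. They are bounded self-adjoint operators.

Let $M\in\cM$, $m\in(X,2X]$ and $y\in(Y,2Y]$, with $(y,mNP(z))=1$. The vector $(Mm,y)$ is primitive and lies in exactly one $\Gamma_\lambda$, so it gives an allowed state $((Mm,y),M)$. Let $\cS$ be the set of these states, so that $|\cS|\ll|\cM|N$.

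\begin{lem}
\label{le:transfer}
There is $Z=\exp(O(J\log A))$ such that at most $Z$ states can be reached from any $s\in\cS$ in at most $2R$ steps of non-zero weight. Moreover
\begin{align}
\label{eq:trace}
\sum_{s\in\cS}\mathcal{W}^{2R}(s,s)&\ll|\cM|N\left(CJ^\ell L/Q\right)^{2R},\\
\label{eq:bad}
\sum_{s\in\cS\text{ bad}}\ \sum_{s'}|\mathcal{W}_0(s,s')|&\ll|\cM|NJ^\ell Q^3A^{-1/4}.
\end{align}
\end{lem}

\begin{proof}
Fix $M$ and $y$. For $m$ coprime to $y$, let $y^*\in[0,y)$ satisfy $Mmy^*\equiv N\pmod y$. The vectors
\[
v=(Mm,y)\quad\text{and}\quad v^*=\left(\frac{Mmy^*-N}y,\ y^*\right)
\]
lie in the same $\Gamma_\lambda$, and their usual determinant is $N$, so they form a basis. We use it to identify $\Gamma_\lambda$ with $\Z^2$. Our state becomes $s_0=((1,0),M)$, and we have
\begin{gather*}
H(r,n)=\frac yY(r+n\xi),\qquad\xi=\frac{y^*}y,\\
\omega_p=\{(r,n)\colon rMmy+n(Mmy^*-N)\equiv0\ (p)\}.
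\end{gather*}
For $p\mid M$ the line $\omega_p$ is $[(1,0)]_p$. For $p\nmid M$ it depends only on $(m,y^*)$ modulo $p$. If this pair is uniformly distributed in $\mathbb{F}_p^2$, then $[(1,0)]_p$ has probability $1/p$, and each of the other $p$ lines has probability $(p-1)/p^2$. We take this distribution for every $p\in\cP$ in Proposition~\ref{pr:model}, and write $\E'$ for expectation conditioned on $s_0$ being allowed.

Let $\Theta(\xi,\omega)$ be either $W_\omega^{2R}(s_0,s_0)$ or $\one_{s_0\text{ bad}}\sum_{s'\text{ allowed}}|W_0(s_0,s')|$. We claim that
\begin{equation}
\label{eq:equi}
\sum_{\substack{X<m\leq2X\\ (m,y)=1}}\Theta(\xi,\omega)=\frac{\varphi(y)}yX\int_0^1\E'\Theta(\xi,\omega)\,d\xi+O\left(Xz^{-1/4}\right).
\end{equation}

Each step of non-zero weight has determinant $O(A(2^\ell A)^J)$. Hence, by~\eqref{eq:slopes}, every vertex reached from $(1,0)$ in at most $2R$ steps lies in a box $|r|,|n|\leq Z_0=\exp(O(J\log A))$, independent of $\xi$. Since also $|\cM|\leq\exp(O(J\log A))$, this proves the first assertion of the lemma. It also shows that $\Theta$ is a sum over $\exp(O(RJ\log A))\leq\exp(L^{1/3})$ possible sequences of states. Each summand is a product of weights, which depends only on $\xi$ and is at most $1$ in size, times the indicator that the sequence is allowed.

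For a primitive $v'$ in the box, the set of $\xi\in[0,1)$ for which $v'$ is a vertex is an interval. On this interval $\xi(v')$ can be taken to be a monotonic fractional linear function of $\xi$, of size $O(Z_0)$. So each of the conditions in Definition~\ref{def:good} changes its truth value $\exp(O(J\log A))$ times. Consequently $[0,1)$ splits into at most $\exp(L^{1/3})$ intervals on which all the weights are constant.

Whether a given sequence is allowed depends only on $(m,y^*)$ modulo a product $q$ of at most $2R\ell$ primes of $\cP$ not dividing $M$. Here $q\leq\exp(L^{1/3})$ and $(q,y)=1$. We now apply Lemma~\ref{le:hyperbola} for each sequence, each interval and each pair of classes modulo $q$. The main terms add up to the main term of~\eqref{eq:equi}. The errors add up to $O(Xy^{-1/3}\exp(4L^{1/3}))$, and~\eqref{eq:equi} follows because $y>z$.

For the first choice of $\Theta$, Proposition~\ref{pr:model} bounds $\E'\Theta$ by $(CJ^\ell L/Q)^{2R}$, which is at least $1$. For the second choice,~\eqref{eq:rowsum} gives $\E'\Theta\ll J^\ell Q^3$, and $\Theta$ vanishes outside a set of $\xi$ of measure $O(A^{-1/4})$. Summing~\eqref{eq:equi} over $M$ and $y$ gives~\eqref{eq:trace} and~\eqref{eq:bad}.
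\end{proof}

\subsection{Proof of Proposition~\ref{pr:minor}}
\label{ssec:end}
Writing $u=my'$ and $u'=m'y$, we have
\begin{equation}
\label{eq:opened}
\int_{\mathfrak{m}}T(\theta)\,d\theta=\sum_{(a,b)=1}\gamma_a\overline{\gamma_b}\sum_{bmy'\equiv am'y\ (N)}\alpha(m)\overline{\beta(y)}\,\overline{\alpha(m')}\beta(y')\,\cK(t-b+a),
\end{equation}
where $tN=bmy'-am'y$. In any non-zero term we have $t\neq0$, because $a$ is coprime to $bmy'$, and we have $|t|<z$. A prime dividing $(m,y)$ or $(m',y')$ would divide $t$ and exceed $z$. Hence $(m,y)=(m',y')=1$.

Define $\Psi$ on $\cS$ by $\Psi((Mm,y),M)=\overline{\alpha(m)}\beta(y)$, and let it vanish elsewhere. For each $D\in\cD$ coprime to $ab$, a term of~\eqref{eq:opened} gives the states
\[
s=((Dbm,y),Db)\quad\text{and}\quad s'=((Dam',y'),Da).
\]
The congruence in~\eqref{eq:opened} says exactly that they lie in the same $\Gamma_\lambda$, and their determinant there is $Dt$. Conversely, every edge between states in the support of $\Psi$ arises once in this way. Therefore
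\begin{equation}
\label{eq:lift}
D_0\int_{\mathfrak{m}}T(\theta)\,d\theta=\langle\Psi,\mathcal{W}_0\Psi\rangle,\qquad D_0=\prod_{i=1}^\ell\binom{|\cP_i|-2}J.
\end{equation}
As $|\cP_i|\geq2J+2$ and $|\cM|=\prod_i\binom{|\cP_i|}{J+1}$, we have $|\cM|/D_0\ll AJ^{-\ell}$.

We have $|\Psi|\ll L^2$. So by~\eqref{eq:bad}, replacing $\mathcal{W}_0$ by $\mathcal{W}$ in~\eqref{eq:lift} introduces an error $O(|\cM|NL^4J^\ell Q^3A^{-1/4})$. By the spectral theorem and H\"older's inequality,
\[
|\langle\Psi,\mathcal{W}\Psi\rangle|\leq\Vert\Psi\Vert_2^{2-1/R}\langle\Psi,\mathcal{W}^{2R}\Psi\rangle^{1/(2R)}.
\]
Since $\mathcal{W}^{2R}$ is positive semidefinite, $2|\mathcal{W}^{2R}(s,s')|\leq\mathcal{W}^{2R}(s,s)+\mathcal{W}^{2R}(s',s')$. Thus Lemma~\ref{le:transfer} gives
\[
\langle\Psi,\mathcal{W}^{2R}\Psi\rangle\ll L^4Z\sum_{s\in\cS}\mathcal{W}^{2R}(s,s)\ll L^4Z|\cM|N\left(CJ^\ell L/Q\right)^{2R}.
\]
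Here $Z^{1/(2R)}=\exp(O(J^{-1}\log A))\ll1$, and $\Vert\Psi\Vert_2^2\ll L^4|\cM|N$. Altogether
\[
\langle\Psi,\mathcal{W}_0\Psi\rangle\ll|\cM|NJ^\ell L^5/Q.
\]
Dividing by $D_0$, we obtain Proposition~\ref{pr:minor}.

\end{document}
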